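# The sharp growth of multilinear Calderón commutators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how the norm of the multilinear Calderón commutator depends on its order $n$. On products of $L^{p_i}$ spaces with $1<p_i\le\infty$, the optimal growth is $\sqrt n$. If the coefficients are real, the norm is bounded independently of $n$. More precisely, with $m$ complex and $n-m$ real coefficients, the best constant is comparable to $\sqrt{1+m}$. The estimates hold for maximal truncations and include the quasi-Banach range.

## 1. Introduction

Write $\langle a\rangle_I$ for the average of $a$ over $I$, and $[x,y]$ for the interval with endpoints $x,y$ in either order. The $n$-th Calderón commutator is
$$
\mathcal C_n(f;a_1,\dots,a_n)(x)=\mathrm{p.v.}\int_{\mathbb R}\prod_{i=1}^n\langle a_i\rangle_{[x,y]}\,\frac{f(y)}{x-y}\,dy .
$$
Let $\mathcal C_n^*$ be the supremum of the moduli of the integrals over $\eta<|x-y|\le\eta'$, where $0<\eta<\eta'<\infty$. It dominates the principal value wherever the latter exists. When all $a_i$ equal $A'$, one obtains the classical operator $T_{A,n}$ with kernel $(A(x)-A(y))^n/(x-y)^{n+1}$.

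### Previous results

For the ratio $\|T_{A,n}\|_{L^2\to L^2}/\|A'\|_\infty^n$, Coifman, McIntosh and Meyer [CMM] proved the bound $Cn^4$, and Christ and Journé [CJ] proved $C_\varepsilon n^{1+\varepsilon}$. Hernández, Mateu and Prat [HMP1] proved the bound $Cn$, announced in [V], for real $A$. They also obtained $\sqrt n$ under extra regularity assumptions.

Most recently, the same authors [HMP2] proved a bound independent of $n$, for a single **real** function $A$ and the principal value operator on $L^2$. Their contour argument uses that $A$ is real. They note that they do not obtain uniform bounds for the truncations. Passing from their result to distinct coefficients by polarization costs an exponential factor.

For general exponents, Muscalu [M, Theorem 1.1] proved that $\mathcal C_n:L^{p_0}\times\dots\times L^{p_n}\to L^p$, for $1\le p<\infty$, has norm at most $C(n)C(l)\prod_i C(p_i)$. Here $C(n)$ grows polynomially and $l$ is the number of finite exponents. In the same range, Seeger, Smart and Street [SSS] obtained $Cn^2\log^3(2+n)$, with $C$ depending on a lower bound for $\min_ip_i-1$; their theorem also covers higher dimensions. For fixed $n$, boundedness in the range $p<1$ is proved in [DGY].

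### New results

**Theorem 1.** *Let $n\ge1$, let $1<p_0,\dots,p_n\le\infty$, and suppose $1/p=\sum_{i=0}^n1/p_i>0$. Choose $\tau\in(1,\infty)$ with $p\le\tau\le\min_ip_i$. If at most $m$ of the functions $a_1,\dots,a_n$ are not real-valued, then*
$$
\|\mathcal C_n^*(f;a_1,\dots,a_n)\|_p\le (C_\tau/p)^{\tau/p}\,\sqrt{1+m}\;\|f\|_{p_0}\prod_{i=1}^n\|a_i\|_{p_i},
$$
*where $C_\tau$ depends only on $\tau$.*

One can always take $\tau=\min_ip_i$. If $p>1$ one can take $\tau=p$, and then the constant in front of $\sqrt{1+m}$ depends only on $p$.

**Theorem 2.** *(a) For every $n\ge1$,*
$$
\sup\big\{\|\mathcal C_n(\mathbf 1_{[0,1]};a,\dots,a)\|_{L^2(0,1)}:\ a\in C^\infty(\mathbb R;\mathbb C),\ |a|\equiv1\big\}\ \ge\ \pi\sqrt n .
$$
*(b) There is an absolute $c>0$ such that, for all $0\le m\le n$ and all exponents in Theorem 1, the best constant in that inequality is at least $c^{1+1/p}\sqrt{1+m}$. This remains true with $\mathcal C_n$ in place of $\mathcal C_n^*$.*

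These theorems improve on the earlier results in three ways.

- The optimal factor $C(n)$ in Muscalu's theorem is $\sqrt n$. The factor $C(l)$ and the restriction $p\ge1$ can be removed.
- The uniform bound of [HMP2] extends to distinct real coefficients, to all the exponents above, and to maximal truncations.
- That uniform bound fails for complex $A$. The supremum of $\|T_{A,n}\|_{L^2\to L^2}$ over complex $A$ with $\|A'\|_\infty\le1$ lies between $\pi\sqrt n$ and $C\sqrt n$.

We do not treat the weak-type endpoints $p_i=1$.

Theorem 1 comes from a general criterion that assumes no pointwise smoothness of the kernel. Let $\mathcal I$ be the set of compact nondegenerate intervals. For $G:\mathcal I\to\mathbb C$ and $x<y<z$, put
$$
\Delta G(x,y,z)=\frac{y-x}{z-x}\,G([x,y])+\frac{z-y}{z-x}\,G([y,z])-G([x,z]).
$$
Let $M\ge1$. Call a Borel function $P:\mathcal I\to\mathbb C$ **$M$-controlled** if $|P|\le1$ and there is a Borel function $B:\mathcal I\to[0,M]$ with
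$$
|\Delta P|\le\Delta B\quad\text{everywhere.}\tag{1}
$$
Let $T_P^*$ be the maximal truncation, defined as above, of the kernel $P([x,y])/(x-y)$.

**Theorem 3.** *If $P$ is $M$-controlled, then $\|T_P^*f\|_q\le C_q\sqrt M\,\|f\|_q$ for all $1<q<\infty$.*

For example, $P(I)=F(\langle a\rangle_I)$ is $2$-controlled whenever $F$ is a continuous convex function with $|F|\le1$ on a closed convex set containing the values of $a$, in any dimension. If $a$ is real and $|a|\le L$, the choice $P=(1+i\langle a\rangle_I)^{-1}$, $B=2(1+\langle a\rangle_I^2)^{1/2}$ recovers Murai's bound $C\sqrt{1+L}$ for the Cauchy integral [Mu].

### Sources of the ideas and tools used

Lemma 5 uses the symmetrization of Melnikov and Verdera [MV], which was applied to commutators in [V, HMP1]. Telescoping a nonnegative defect over scales is familiar from the travelling salesman theory [J, S]. Condition (1) is modelled on the control functions of delta-convex maps [VZ], and Section 3 constructs what is usually called a Bellman function. The multiscale example in Section 5 is in the spirit of David's example for the Cauchy integral [D].

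We write $\mathcal M$ for the uncentred Hardy–Littlewood maximal operator over closed intervals. Apart from its boundedness, we need only the following standard form of the $T1$ theorem [DJ], combined with Cotlar's inequality; see [G, §§4.2–4.3].

**T1 theorem.** *Let $0<\delta\le1$. Let $K(x,y)=-K(y,x)$ satisfy*
$$
|K(x,y)|\le\frac A{|x-y|},\qquad |K(x,y)-K(x',y)|\le\frac{A|x-x'|^\delta}{|x-y|^{1+\delta}}\quad\text{if }|x-x'|\le\tfrac12|x-y| .
$$
*Suppose the operators $T_\eta f(x)=\int_{|x-y|>\eta}K(x,y)f(y)\,dy$ satisfy $\|T_\eta\mathbf 1_R\|_{L^2(R)}\le A|R|^{1/2}$ for all $R\in\mathcal I$ and $\eta>0$. Then the maximal truncation has norm at most $C_{q,\delta}A$ on $L^q$, for $1<q<\infty$.*

Constants without subscripts are absolute unless stated otherwise.

## 2. Proof of Theorem 3

Fix $P$, $B$ and $M$ as in (1). We first verify the testing condition for $P$. We then approximate $P$ by a function that gives a standard kernel, and bound the error by a positive operator.

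### 2.1. Partitions

A *partition* of $I\in\mathcal I$ is a finite or countable family $\mathcal U$ of nonoverlapping subintervals whose lengths sum to $|I|$. For bounded $G$, define its *defect*
$$
\operatorname{def}_G(\mathcal U)=\sum_{J\in\mathcal U}|J|G(J)-|I|G(I).
$$
If a member $J$ of $\mathcal U$ is replaced by a partition of $J$, the defect changes by the defect of that partition of $J$. Splitting one interval at a time and using (1), we get
$$
|\operatorname{def}_P(\mathcal U)|\le\operatorname{def}_B(\mathcal U)\le M|I|\tag{2}
$$
for finite partitions. In particular, refining a finite partition does not decrease $\operatorname{def}_B$. Inequality (2) extends to countable partitions: keep finitely many intervals, add the complementary intervals, and pass to the limit.

Now let $\mathcal U$ be a partition of $[0,1]$. For $I=[x,x+r]$ put
$$
G_{\mathcal U}(I)=\sum_{U\in\mathcal U}|U|\,G(x+rU),\qquad H(\mathcal U)=\sum_{U\in\mathcal U}|U|\log\frac1{|U|}.
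$$
By (2),
$$
|P_{\mathcal U}-P|\le B_{\mathcal U}-B.\tag{3}
$$
Give $\mathcal I$ the measure $d\mu=dx\,dr/r$.

**Lemma 4.** *Let $B:\mathcal I\to[0,M]$ be Borel with $\Delta B\ge0$. For every partition $\mathcal U$ of $[0,1]$ and every $R\in\mathcal I$,*
$$
\int_{\{I\subset R\}}(B_{\mathcal U}-B)\,d\mu\le M\,H(\mathcal U)\,|R|.
$$

*Proof.* The set $\mathcal T_\eta=\{I\subset R:|I|>\eta\}$ has finite measure. Let $U=[\alpha,\alpha+\lambda]\subset[0,1]$. In coordinates, the map $[x,x+r]\mapsto x+rU$ is $(x,r)\mapsto(x+\alpha r,\lambda r)$. It is a bijection of $\mathcal I$ that preserves $\mu$ and maps $\mathcal T_\eta$ into $\mathcal T_{\lambda\eta}$. Hence
$$
\int_{\mathcal T_\eta}B(x+rU)\,d\mu\le\int_{\mathcal T_{\lambda\eta}}B\,d\mu\le\int_{\mathcal T_\eta}B\,d\mu+M|R|\log\frac1\lambda .
$$
Multiply by $\lambda$, sum over $U\in\mathcal U$, and subtract $\int_{\mathcal T_\eta}B\,d\mu$. Since $B_{\mathcal U}-B\ge0$, monotone convergence as $\eta\to0$ finishes the proof. ∎

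### 2.2. The testing condition

Let $K(x,y)=P([x,y])/(x-y)$, and let $T_\eta$ be its truncation to $|x-y|>\eta$.

**Lemma 5.** *For all $R\in\mathcal I$ and $\eta>0$, $\ \int_R|T_\eta\mathbf 1_R|^2\le CM|R|$.*

*Proof.* The left side is the integral of $K(x,y)\overline{K(x,z)}$ over the triples in $R^3$ with $|x-y|>\eta$ and $|x-z|>\eta$. Where $|y-z|\le\eta$ we have $|x-y|\le2|x-z|$. That part therefore contributes at most
$$
|R|\cdot2\eta\int_{|t|>\eta}\frac{2\,dt}{t^2}=8|R|.
$$

The remaining region is invariant under permutations of $(x,y,z)$. For $x<y<z$ write $z=x+r$, $y=x+\theta r$, and
$$
u=P([x,y]),\qquad v=P([y,z]),\qquad w=P([x,z]).
$$
The sum of the integrand over the six permutations is
$$
\frac2{r^2}\operatorname{Re}\Big(\frac{u\bar w}\theta+\frac{v\bar w}{1-\theta}-\frac{u\bar v}{\theta(1-\theta)}\Big)=\frac{2S}{\theta(1-\theta)r^2},
$$
where $S=\operatorname{Re}\big[((1-\theta)u+\theta v)\bar w-u\bar v\big]$.

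Let $w_0=\theta u+(1-\theta)v=w+\Delta P$. Replacing $w$ by $w_0$ changes $S$ by at most $|\Delta P|$, and turns it into the nonnegative quantity
$$
\theta(1-\theta)|u-v|^2=\theta|u|^2+(1-\theta)|v|^2-|w_0|^2\le\Delta(|P|^2)+2|\Delta P| .
$$
Thus $|S|\le\Delta B_1$, where $B_1=|P|^2+3B$ takes values in $[0,4M]$.

We have $dx\,dy\,dz=r\,dx\,dr\,d\theta$. Apply Lemma 4 to $B_1$ and the partition $\{[0,\theta],[\theta,1]\}$. The symmetric region then contributes at most
$$
8M|R|\int_0^1\frac{\theta\log\frac1\theta+(1-\theta)\log\frac1{1-\theta}}{\theta(1-\theta)}\,d\theta\le CM|R|.\qquad∎
$$

### 2.3. Regularization

Let $0<\varepsilon\le1/4$, and fix a probability density in $C_c^\infty((1,2))$. Let $s_k,s_k'$, for $k\ge1$, be independent random variables with this density. Put
$$
t_k=\varepsilon2^{-k}s_k,\qquad t_k'=1-\varepsilon2^{-k}s_k'.
$$
These points define a random partition $\mathcal U$ of $[0,1]$ into the intervals
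$$
U_0=[t_1,t_1'],\qquad U_{-k}=[t_{k+1},t_k],\qquad U_k=[t_k',t_{k+1}']\qquad(k\ge1).
$$
We have $|U_0|\ge1-2\varepsilon$ and $|U_{\pm k}|\le2\varepsilon2^{-k}$. Since $\lambda\log(1/\lambda)\le\min(\sqrt\lambda,1-\lambda)$ on $(0,1]$, every realization satisfies
$$
H(\mathcal U)\le C\sqrt\varepsilon.\tag{4}
$$
Define
$$
\widetilde P=\mathbb E\,P_{\mathcal U},\qquad E=\mathbb E\,B_{\mathcal U}-B.
$$
Then $|\widetilde P|\le1$, and $|P-\widetilde P|\le E$ by (3).

**Lemma 6.** *For $0<\delta\le1/2$, the kernel $\widetilde P([x,y])/(x-y)$ satisfies the two kernel estimates of the T1 theorem with $A=C\varepsilon^{-\delta}$.*

*Proof.* Let $h_k(\alpha,\beta)$ be $\beta-\alpha$ times the joint density of the endpoints of $U_k$. It is smooth and compactly supported in $\{0<\alpha<\beta<1\}$. By scaling,
$$
\|h_0\|_1\le1,\quad\|\nabla h_0\|_1\le C/\varepsilon,\qquad\|h_k\|_1\le2^{-|k|},\quad\|\nabla h_k\|_1\le C\quad(k\ne0).
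$$
We have $\widetilde P=\sum_{k\in\mathbb Z}P_k$, where for $r=y-x>0$
$$
P_k([x,y])=\frac1{r^2}\iint h_k\Big(\frac{u-x}r,\frac{v-x}r\Big)P([u,v])\,du\,dv .
$$
Therefore $|P_k|\le\|h_k\|_1$. Differentiating under the integral sign gives
$$
|\nabla_{x,y}P_k|\le Cr^{-1}(\|h_k\|_1+\|\nabla h_k\|_1).
$$
If one endpoint of $[x,y]$ moves by $tr$ with $0<t\le1/2$, then $\widetilde P$ changes by at most
$$
C\min(1,t/\varepsilon)+C\sum_{k\ne0}\min(2^{-|k|},t)\le C(t/\varepsilon)^\delta+Ct^{1/2}\le C(t/\varepsilon)^\delta .
$$
Together with $|\widetilde P|\le1$, this proves the lemma. ∎

### 2.4. The error operator

Put
$$
\mathcal Ef(x)=\int E([x,y])\frac{|f(y)|}{|x-y|}\,dy .
$$

**Lemma 7.** *Let $2<s<\infty$, $s'=s/(s-1)$ and $\delta=1/(4s-2)$. For $s'<q<s$,*
$$
\|\mathcal Ef\|_q\le C_{q,s}\,M\varepsilon^\delta\|f\|_q .
$$

*Proof.* By the one-third trick, there are two dyadic grids such that every $I\in\mathcal I$ lies in an interval $Q$ of one of them with $|Q|\le6|I|$. Fix one of the grids. In this proof $J,Q,R$ denote its closed intervals. For $1\le\nu<\infty$ set
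$$
\mathcal W_Q=\{(x,y)\in Q^2:|x-y|\ge|Q|/6\},\qquad
e_\nu(Q)=\Big(\frac1{|Q|^2}\iint_{\mathcal W_Q}E([x,y])^\nu\,dx\,dy\Big)^{1/\nu}.
$$

*Step 1: a small bound for $\nu=1$.* We have $\sum_Q|Q|^{-1}\mathbf 1_{\mathcal W_Q}(x,y)\le2/|x-y|$. Lemma 4 and (4) therefore give
$$
\sum_{Q\subset R}e_1(Q)|Q|\le4\int_{\{I\subset R\}}E\,d\mu\le CM\sqrt\varepsilon\,|R|.\tag{5}
$$

*Step 2: a bound for every $\nu$.* Let $d(J)\ge0$ be the $B$-defect of the partition of $J$ into its halves. The sum of $d(J)$ over the first $N$ generations inside $R$ is the defect of a partition of $R$. Hence, by (2),
$$
\sum_{J\subset R}d(J)\le M|R|.\tag{6}
$$

Let $\mathcal V$ be a finite partition of an arbitrary interval $I\subset Q$, and let $Z$ be its set of endpoints. We claim that
$$
\operatorname{def}_B(\mathcal V)\le\sum_{J\subset Q,\ J\cap Z\ne\emptyset}d(J).\tag{7}
$$
Starting from $Q$, bisect every dyadic interval that meets $Z$, for $N$ generations. This gives a partition of $Q$ whose defect is at most the right side of (7). Its members that meet $Z$ have length $2^{-N}|Q|$. By (2), cutting them at the points of $Z$ increases the defect by at most $M(\#Z)2^{-N}|Q|$.

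The resulting partition refines the partition of $Q$ formed by $\mathcal V$ and the closures of the components of $Q\setminus I$. The latter has defect at least $\operatorname{def}_B(\mathcal V)$. Letting $N\to\infty$ proves (7).

Let $\Sigma=\{0,1\}\cup\{t_k,t_k':k\ge1\}$. Apply (7) to the partition of $[x,x+r]\subset Q$ at the points $x+rt_k$ and $x+rt_k'$ with $k\le N$. Letting $N\to\infty$ and taking expectations gives
$$
r\,E([x,x+r])\le\mathbb E\sum_{J\subset Q}d(J)\,\mathbf 1_{J-r\Sigma}(x).\tag{8}
$$

Put $\lambda=|J|/|Q|$. Since $t_k\le2^{-k}$ and $1-t_k'\le2^{-k}$, the set $\Sigma$ is covered by at most $2+2\log_2(1/\lambda)\le C\lambda^{-1/2}$ intervals of length $\lambda$. So for every $r\le|Q|$,
$$
|J-r\Sigma|\le C\lambda^{-1/2}|J|=C\lambda^{1/2}|Q|.
$$
On $\mathcal W_Q$ we have $r\ge|Q|/6$. Minkowski's inequality applied to (8) yields
$$
e_\nu(Q)|Q|\le C\sum_{J\subset Q}d(J)\Big(\frac{|J|}{|Q|}\Big)^{1/(2\nu)}.
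$$
Sum over $Q\subset R$. For each $J$ the sum over $Q\supset J$ is geometric, so (6) gives
$$
\sum_{Q\subset R}e_\nu(Q)|Q|\le C_\nu M|R|.\tag{9}
$$

*Step 3: interpolation.* Since $\frac1s=2\delta+\frac{1-2\delta}{2s}$, Hölder's inequality gives $e_s\le e_1^{2\delta}e_{2s}^{1-2\delta}$. A second application of Hölder's inequality, with (5) and (9), gives
$$
\sum_{Q\subset R}e_s(Q)|Q|\le C_sM\varepsilon^\delta|R|.\tag{10}
$$

*Step 4: Carleson embedding.* Let $f\in L^q$ and $g\in L^{q'}$ be nonnegative, and put $h=\big(\mathcal M(f^{s'})\,\mathcal M(g^{s'})\big)^{1/s'}$. Since $q,q'>s'$, we have $\|h\|_1\le C_{q,s}\|f\|_q\|g\|_{q'}$. By Hölder's inequality,
$$
\iint_{\mathcal W_Q}\frac{E([x,y])}{|x-y|}f(y)g(x)\,dx\,dy\le6\,e_s(Q)|Q|\inf_Qh .
$$
Applying (10) to the maximal dyadic intervals contained in $\{h>t\}$, we get
$$
\sum_Qe_s(Q)|Q|\inf_Qh\le\int_0^\infty\sum_{Q\subset\{h>t\}}e_s(Q)|Q|\,dt\le C_sM\varepsilon^\delta\|h\|_1 .
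$$
The sets $\mathcal W_Q$ from the two grids cover $\{x\ne y\}$, so the lemma follows by duality. ∎

### 2.5. Conclusion of the proof

Given $q$, fix $s>\max(q,q')$ and put
$$
\delta=\frac1{4s-2},\qquad\varepsilon=\tfrac14M^{-1/(2\delta)}.
$$
Then $M\varepsilon^\delta\le\sqrt M$ and $\varepsilon^{-\delta}\le2\sqrt M$. By Lemma 7, $\mathcal E$ has norm at most $C_q\sqrt M$ on both $L^2$ and $L^q$.

Corresponding truncated integrals of $f$ for $P$ and $\widetilde P$ differ by at most $\mathcal Ef$. By Lemmas 5 and 6, the kernel of $\widetilde P$ therefore satisfies all hypotheses of the T1 theorem with $A=C_q\sqrt M$. Since $T_P^*f\le T_{\widetilde P}^*f+\mathcal Ef$, Theorem 3 follows. ∎

## 3. A control function for the product

Let $V=\mathbb C^m\times\mathbb R^{n-m}$, regarded as a real Euclidean space, and consider the convex set
$$
\mathcal K=\Big\{(z,w)\in V\times\mathbb R:\ \sum_{i=1}^n(|z_i|-1)_+\le w\Big\}.
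$$
The extra variable $w$ will let us handle unbounded coefficients. Fix a smooth $\phi:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Define
$$
\psi(\zeta)=\sqrt{\frac{1+|\zeta|^2}2}-1,\qquad\Lambda(z,w)=\sum_{i=1}^n\psi(z_i)-w,
$$
$$
F(z,w)=\phi(w)\prod_{i=1}^nz_i,\qquad G(z,w)=e^{\Lambda(z,w)}+e^{-w}.
$$

**Lemma 8.** *On $\mathcal K$ we have $|F|\le e^2$ and $0\le G\le2$. If primes denote derivatives in any fixed direction $(h,k)\in V\times\mathbb R$, then on $\mathcal K$*
$$
|F''|\le C_0(1+m)\,G'',
$$
*where $C_0\ge1$ is absolute.*

*Proof.* We use the following elementary properties of $\psi$:
$$
\tfrac12(|\zeta|-1)\le\psi(\zeta)\le(|\zeta|-1)_+,\qquad|\nabla\psi|\le1,\qquad\nabla^2\psi\ge2^{-1/2}(1+|\zeta|^2)^{-3/2}\,\mathrm{Id}.
$$
For real $t$, the function $2\nabla\psi(t)=t\sqrt{2/(1+t^2)}$ agrees with $1/t$ at $t=\pm1$. Hence
$$
\Big|\frac1t-2\nabla\psi(t)\Big|\le C\big||t|-1\big|\qquad(t\in\mathbb R,\ \tfrac12\le|t|\le3).\tag{11}
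$$

On $\mathcal K$ we have $\Lambda\le0$, $w\ge0$ and $\prod|z_i|\le e^w$. This gives the bounds on $F$ and $G$. Moreover,
$$
G''=e^\Lambda\big((\Lambda')^2+\Lambda''\big)+e^{-w}k^2\ge0 .
$$
If $w>2$ then $F''=0$. So assume $w\le2$, which forces $|z_i|\le3$ for all $i$. Put
$$
D=\sum_i\big||z_i|-1\big|,\qquad N=|h|+|k|+|\Lambda'|,
$$
where $|h|$ is the Euclidean norm. Since $\sum_i(|z_i|-1)=-D+2\sum_i(|z_i|-1)_+$, we have
$$
-D\le\sum_i(|z_i|-1)\le4-D.\tag{12}
$$
The first inequality gives $\Lambda\ge-D/2-2$, and therefore
$$
G''\ge c\,e^{-D/2}N^2.\tag{13}
$$
The second inequality in (12), together with $|z_i|\le e^{|z_i|-1}$, shows that the product of the $|z_i|$ with at most two factors omitted is at most $e^{6-D}$.

Let $\mathcal G=\{i>m:|z_i|\ge1/2\}$. At most $m+2D$ indices lie outside $\mathcal G$. Put
$$
\sigma=\sum_{i\in\mathcal G}\frac{h_i}{z_i},\qquad\rho=\sum_{i\notin\mathcal G}|h_i|\le\sqrt{m+2D}\,|h| .
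$$
The product $\Pi_{\mathcal G}=\prod_{i\in\mathcal G}z_i$ satisfies
$$
\Pi_{\mathcal G}'=\sigma\Pi_{\mathcal G},\qquad\Pi_{\mathcal G}''=\Big(\sigma^2-\sum_{i\in\mathcal G}\frac{h_i^2}{z_i^2}\Big)\Pi_{\mathcal G}.
$$
Applying Leibniz's rule to the remaining factors, we find that $\Pi=\prod_{i=1}^nz_i$ satisfies
$$
|\Pi|\le e^{6-D},\qquad|\Pi'|\le e^{6-D}(|\sigma|+\rho),\qquad|\Pi''|\le e^{6-D}\big((|\sigma|+\rho)^2+4|h|^2\big).
$$
Consequently
$$
|F''|\le Ce^{-D}(|\sigma|+\rho+|h|+|k|)^2.
$$

It remains to estimate $\sigma$, and here we use that $z_i$ and $h_i$ are real for $i\in\mathcal G$. From (11) and the identity $\sum_{i=1}^n\nabla\psi(z_i)\cdot h_i=\Lambda'+k$, we obtain
$$
|\sigma|\le2\Big|\sum_{i\in\mathcal G}\nabla\psi(z_i)\cdot h_i\Big|+CD|h|\le2|\Lambda'|+2|k|+2\rho+CD|h| .
$$
Thus
$$
|F''|\le C(1+m)(1+D)^2e^{-D}N^2\le C(1+m)e^{-D/2}N^2 .
$$
Comparison with (13) proves the lemma. ∎

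**Proposition 9.** *Let $b_1,\dots,b_n,v$ be locally integrable, with $b_i$ real for $i>m$ and $\sum_i(|b_i|-1)_+\le v$ almost everywhere. Put $P(I)=\phi(\langle v\rangle_I)\prod_i\langle b_i\rangle_I$. Then*
$$
\|T_P^*g\|_q\le C_q\sqrt{1+m}\,\|g\|_q\qquad(1<q<\infty).
$$

*Proof.* By Jensen's inequality, the point $X(I)=(\langle b_1\rangle_I,\dots,\langle b_n\rangle_I,\langle v\rangle_I)$ lies in $\mathcal K$. Also $P=F\circ X$. By Lemma 8, the function $C_0(1+m)G-\operatorname{Re}(\omega F)$ is convex on $\mathcal K$ for every unimodular $\omega\in\mathbb C$.

Since $\Delta X=0$, this convexity gives $\operatorname{Re}(\omega\,\Delta P)\le C_0(1+m)\,\Delta(G\circ X)$ for all such $\omega$. Hence $e^{-2}P$ is $2C_0(1+m)$-controlled, and Theorem 3 applies. ∎

Taking $v=0$ already proves Theorem 1 when $p_1=\dots=p_n=\infty$.

## 4. Proof of Theorem 1

In this section constants may depend on $\tau$. Reorder the coefficients so that $a_i$ is real for $i>m$. Write $a_0=f$, normalize $\|a_i\|_{p_i}=1$ for $0\le i\le n$, and put
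$$
\kappa=\sqrt{1+m},\qquad Tg=\mathcal C_n^*(g;a_1,\dots,a_n),
$$
$$
\gamma_i=\frac\tau{p_i}\in[0,1],\qquad\gamma=\sum_{i=0}^n\gamma_i=\frac\tau p\ge1,\qquad W=\sum_{i\ge0:\ \gamma_i>0}\gamma_i|a_i|^{1/\gamma_i}.
$$
Then $0<\|W\|_\tau\le\gamma$. For $k\in\mathbb Z$ let
$$
O_k=\{\mathcal MW>2^k\},\qquad\omega_k=2^{k\tau}|O_{k-1}|.
$$
The maximal theorem gives
$$
\sum_k\omega_k\le C\gamma^\tau.\tag{14}
$$

**Localized operators.** Let $S_k$ be the maximal truncation of the kernel
$$
\phi\big(2^{-k}\langle W\rangle_{[x,y]}\big)\,\frac{\prod_{i=1}^n\langle a_i\rangle_{[x,y]}}{x-y}.
$$
If $\gamma_i>0$, Young's inequality gives $(t-1)_+\le\gamma_it^{1/\gamma_i}$ for $t\ge0$. If $\gamma_i=0$, then $|a_i|\le1$. Proposition 9 therefore applies to $b_i=2^{-k\gamma_i}a_i$ and $v=2^{-k}W$, and gives
$$
\|S_kg\|_q\le C_q\,\kappa\,2^{k(\gamma-\gamma_0)}\|g\|_q\qquad(1<q<\infty).\tag{15}
$$
The cutoff equals $1$ if $x\notin O_k$ or $y\notin O_k$. Hence $Tg=S_kg$ outside $O_k$. Moreover, $Tg=S_kg$ everywhere if $g$ vanishes on $O_k$.

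**Decomposition of $f$.** Since $0<\mathcal MW<\infty$ almost everywhere, $f=\sum_kf_k$ with $f_k=f\mathbf 1_{O_{k-1}\setminus O_k}$. We have
$$
|f_k|\le2\cdot2^{k\gamma_0}\mathbf 1_{O_{k-1}}\quad\text{a.e.}\tag{16}
$$
This is clear if $\gamma_0=0$. Otherwise it follows from $|f|\le(W/\gamma_0)^{\gamma_0}\le2(\mathcal MW)^{\gamma_0}$.

For $j\in\mathbb Z$, the set $\{Tf>\kappa2^{j\gamma}\}$ is contained in $O_j\cup Y_j\cup Z_j$, where
$$
Y_j=\Big\{\sum_{k\le j}S_kf_k>\tfrac12\kappa2^{j\gamma}\Big\},\qquad Z_j=\Big\{S_j(f\mathbf 1_{O_j})>\tfrac12\kappa2^{j\gamma}\Big\}.
$$

**The set $Y_j$.** Take $q=2\tau$. By (15) and (16),
$$
\|S_kf_k\|_q\le C\kappa\,2^{k(\gamma-1/2)}\omega_k^{1/q}.
$$
Chebyshev's inequality, the bound $\gamma\ge1$, and Hölder's inequality give
$$
2^{j\tau}|Y_j|\le C\Big(\sum_{k\le j}2^{(k-j)(\gamma-1/2)}\omega_k^{1/q}\Big)^q\le C\sum_{k\le j}2^{(k-j)/2}\omega_k .
$$

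**The set $Z_j$.** Use (15) with the exponent $\sigma=(1+\tau)/2\in(1,\tau)$. By (16) and $\gamma_0\le1$,
$$
2^{j\tau}|Z_j|\le C\,2^{j\tau}\sum_{k>j}2^{(k-j)\gamma_0\sigma}|O_{k-1}|\le C\sum_{k>j}2^{-(k-j)(\tau-\sigma)}\omega_k .
$$

Finally, $2^{j\tau}|O_j|\le\omega_j$. Summing over $j$ and using $\gamma p=\tau$ and (14), we get
$$
\|Tf/\kappa\|_p^p\le2^\tau\sum_j2^{j\tau}\big|\{Tf>\kappa2^{j\gamma}\}\big|\le C(\tau/p)^\tau .
$$
This is Theorem 1. ∎

## 5. Proof of Theorem 2

### Part (a)

Fix $n$. For smooth $a$ with $|a|\equiv1$ and $x\in(0,1)$, put
$$
\Gamma_a(x)=\mathcal C_n(\mathbf 1_{[0,1]};a,\dots,a)(x)
=\lim_{\eta\to0}\Big(\int_\eta^x\langle a\rangle_{[x-t,x]}^n\frac{dt}t-\int_\eta^{1-x}\langle a\rangle_{[x,x+t]}^n\frac{dt}t\Big).
$$
Let $X$ be the supremum of $\|\Gamma_a\|_{L^2(0,1)}^2$ over all such $a$. It is finite by Theorem 1. We bound $X$ from below by adding one very fine scale to $a$.

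Every smooth $1$-periodic function $g$ satisfies
$$
\big|\langle g\rangle_{[x-t,x]}-\langle g\rangle_{[x,x+t]}\big|\le2\|g'\|_\infty\min(t,1/t).\tag{17}
$$
Let $u$ be smooth, $1$-periodic and unimodular, with mean $\rho$. By (17), the integral
$$
\Theta(x)=\int_0^\infty\Big(\langle u\rangle_{[x-t,x]}^n-\langle u\rangle_{[x,x+t]}^n\Big)\frac{dt}t
$$
converges absolutely and uniformly. The function $\Theta$ is continuous and $1$-periodic. It has mean zero, by Fubini's theorem and translation invariance.

**Adding a scale.** Put $a_L(x)=a(x)u(Lx)$, which is smooth and unimodular. We claim that, uniformly on each compact interval $J\subset(0,1)$,
$$
\Gamma_{a_L}(x)=\rho^n\Gamma_a(x)+a(x)^n\Theta(Lx)+O(L^{-1/2})\qquad(L\to\infty).\tag{18}
$$
The implied constants here may depend on $a,u,n,J$.

To prove this, split the $t$-integrals at $L^{-1/2}$. Let $I\subset[0,1]$ be an interval of length $t$ with endpoint $x$.

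- For $t\le L^{-1/2}$, use $\langle a_L\rangle_I=a(x)\langle u(L\,\cdot)\rangle_I+O(t)$. Rescale $t$, and bound the tail of the integral defining $\Theta$ by (17). This range contributes $a(x)^n\Theta(Lx)+O(L^{-1/2})$.
- For $t>L^{-1/2}$, integration by parts gives $\langle a_L\rangle_I=\rho\langle a\rangle_I+O(1/(Lt))$, because $u-\rho$ has a bounded primitive. The part of $\Gamma_a(x)$ coming from $t\le L^{-1/2}$ is $O(L^{-1/2})$. So this range contributes $\rho^n\Gamma_a(x)+O(L^{-1/2})$.

This proves (18).

As $L\to\infty$, we have $\Theta(L\,\cdot)\to0$ and $|\Theta(L\,\cdot)|^2\to\|\Theta\|_{L^2(0,1)}^2$ weakly in $L^2(J)$. Since $|a|\equiv1$, it follows that
$$
X\ge\lim_{L\to\infty}\int_J|\Gamma_{a_L}|^2=|\rho|^{2n}\int_J|\Gamma_a|^2+|J|\,\|\Theta\|_{L^2(0,1)}^2 .
$$
Letting $J$ increase to $(0,1)$ and taking the supremum over $a$ gives
$$
(1-|\rho|^{2n})\,X\ge\|\Theta\|_{L^2(0,1)}^2.\tag{19}
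$$

**Choice of $u$.** Take $u=e^{i\beta v/n}$ with $v(x)=\cos2\pi x$ and $0<\beta<1$. Then $|\rho|\ge\operatorname{Re}\rho\ge1-\beta^2/(4n^2)$, so
$$
1-|\rho|^{2n}\le\frac{\beta^2}{2n}.\tag{20}
$$
Any two averages $\xi,\zeta$ of $u$ lie within $\beta/n$ of $1$. Hence $\xi^n-\zeta^n=n(\xi-\zeta)(1+O(\beta))$. Also $n(u-1)=i\beta v+g$, where $\|g'\|_\infty=O(\beta^2)$. By (17), uniformly in $x$,
$$
\begin{aligned}
\Theta(x)&=i\beta\int_0^\infty\big(\langle v\rangle_{[x-t,x]}-\langle v\rangle_{[x,x+t]}\big)\frac{dt}t+O(\beta^2)\\
&=i\beta\sin(2\pi x)\int_0^\infty\frac{1-\cos2\pi t}{\pi t^2}\,dt+O(\beta^2)
=i\pi\beta\sin(2\pi x)+O(\beta^2).
\end{aligned}
$$
Now (19) and (20) give $\beta^2X/(2n)\ge\pi^2\beta^2/2+O(\beta^3)$. Letting $\beta\to0$ yields $X\ge\pi^2n$. ∎

### Part (b)

Suppose $m\ge1$. Apply part (a) with order $m$ to find a smooth unimodular $a$ whose function $\Gamma_a$, of order $m$, satisfies $\|\Gamma_a\|_{L^2(0,1)}^2\ge m$. Theorem 1 gives $\|\Gamma_a\|_{L^4(0,1)}^4\le Cm^2$. By the Paley–Zygmund inequality, $|\Gamma_a|^2\ge m/2$ on a subset of $(0,1)$ of measure at least an absolute constant $c_1>0$.

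Take $f=\mathbf 1_{[0,1]}$. Take $a_i=a\mathbf 1_{[0,1]}$ for $i\le m$ and $a_i=\mathbf 1_{[0,1]}$ for $i>m$. These functions have norm $1$ in every Lebesgue space, and $\mathcal C_n(f;a_1,\dots,a_n)=\Gamma_a$ on $(0,1)$. Hence
$$
\|\mathcal C_n(f;a_1,\dots,a_n)\|_p\ge c_1^{1/p}\sqrt{m/2}.
$$
If $m=0$, the same choice gives the function $\log\frac x{1-x}$ on $(0,1)$, which exceeds $1$ on $(3/4,1)$. ∎

## 6. A consequence in higher dimensions

For a function $a$ on $\mathbb R^d$, put $\langle a\rangle_{[x,y]}=\int_0^1a(tx+(1-t)y)\,dt$.

**Corollary 10.** *Let $\Omega\in L^1(S^{d-1})$ be odd. Take the exponents and $m$ as in Theorem 1, with $p\ge1$. The maximal truncation of the Christ–Journé commutator*
$$
\int_{\mathbb R^d}\frac{\Omega\big((x-y)/|x-y|\big)}{|x-y|^d}\prod_{i=1}^n\langle a_i\rangle_{[x,y]}\,f(y)\,dy
$$
*has $L^p$ norm at most $C_\tau\|\Omega\|_1\sqrt{1+m}\,\|f\|_{p_0}\prod_i\|a_i\|_{p_i}$.*

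*Proof.* We use the Calderón–Zygmund method of rotations. Since $\Omega$ is odd, each truncated integral equals
$$
\frac12\int_{S^{d-1}}\Omega(\theta)\int_{\eta<|t|\le\eta'}\prod_i\langle a_i\rangle_{[x,x-t\theta]}\,f(x-t\theta)\,\frac{dt}t\,d\theta .
$$
For fixed $\theta$, apply Theorem 1 on each line parallel to $\theta$, and then Hölder's inequality on $\theta^\perp$. Minkowski's inequality in $\theta$ finishes the proof. ∎

For odd homogeneous kernels, this improves the growth $n^2\log^3(2+n)$ of [SSS] to $\sqrt n$, and to a constant when the coefficients are real. It does not cover the even kernels treated there.
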